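\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\les}{\lessapprox}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Gibbs measures for dispersion generalized BO]{Invariant Gibbs measures for the dispersion generalized Benjamin-Ono equation, above and below the Benjamin-Ono dispersion}
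\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global solutions, almost surely with respect to the Gibbs measure, for the periodic equation $\partial_tu=\partial_x(|D|^\alpha u-u^2)$, and we prove that this measure is invariant. The result holds for $\alpha_0<\alpha\le2$, where $\alpha_0<1$. It covers all the equations between Benjamin-Ono and KdV, and a range of equations less dispersive than Benjamin-Ono.
\end{abstract}

\section{Introduction}
The purpose of this paper is to extend the theory of invariant measures for the Benjamin-Ono equation, built in \cite{Tz,TV1,TV2,TV3,Deng,DTV}, to equations with no known integrable structure and with possibly weaker dispersion.

We consider real solutions with mean zero of
\begin{equation}\label{eq}
\partial_tu=\partial_x\big(|D|^\alpha u-u^2\big),\qquad x\in\T=\R/2\pi\Z .
\end{equation}
This is the Benjamin-Ono equation for $\alpha=1$ and the KdV equation for $\alpha=2$. For other values of $\alpha$, the only conservation laws at hand are the $L^2$ norm and the Hamiltonian $\int(\frac12u|D|^\alpha u-\frac13u^3)$. Here $\int$ is the mean over $\T$.

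The Gibbs measure is defined as follows. Let $\mu$ be the law of
\[
\sum_{n\in\Z\setminus\{0\}}\frac{g_n}{|n|^{\alpha/2}}e^{inx},
\]
where $(g_n)_{n>0}$ are independent standard complex gaussians and $g_{-n}=\overline{g_n}$. It lives on $H^s$ exactly for $s<(\alpha-1)/2$. Writing $u_n$ for the Fourier coefficients, we set
\[
\cM_N(u)=\sum_{0<|n|\le N}\big(|u_n|^2-|n|^{-\alpha}\big),\qquad \cM=\lim_{N\to\infty}\cM_N,\qquad \Sigma_R=\{|\cM|\le R\}.
\]
The limit exists $\mu$-almost surely when $\alpha>1/2$.

We call a family of Fourier multipliers $S_\la(n)=\zeta(\la,n/\la)$, $\la\ge1$, \emph{admissible} if $\zeta(\la,\xi)$ is real, smooth, even in $\xi$, equal to $1$ for $|\xi|\le1/2$ and to $0$ for $|\xi|\ge1$, and if $(\la\partial_\la)^i\partial_\xi^j\zeta$ is bounded for $i\le1$ and every $j$. The basic example is a cut-off $\zeta$ independent of $\la$. Let $\Phi_\la(t)$ be the flow of
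\begin{equation}\label{trunc}
\partial_tu=\partial_x\big(|D|^\alpha u-S_\la(S_\la u)^2\big),
\end{equation}
and set
\[
P_\la(u)=\frac13\int(S_\la u)^3,\qquad d\rho_{\la,R}=\mathbf 1_{\Sigma_R}e^{P_\la}d\mu .
\]
The Gibbs measure $\rho_R$ is the limit of $\rho_{\la,R}$ as $\la\to\infty$ (see Section~\ref{s:meas}). It is equivalent to $\mu$ on $\Sigma_R$, and the sets $\Sigma_R$ exhaust a set of full $\mu$ measure.

\begin{thm}\label{main}
There is $\alpha_0<1$ such that the following holds for every $\alpha\in(\alpha_0,2]$.
\begin{enumerate}
\item For $\mu$-almost every $u_0$, the functions $\Phi_\la(t)u_0$ converge as $\la\to\infty$, in $C([-T,T];H^s)$ for every $T>0$ and $s<(\alpha-1)/2$, to a limit $u(t)=\Phi(t)u_0$. Two admissible families give the same limit almost surely.
\item For these data, $\partial_x(\pi_Nu)^2$ converges in $C([-T,T];H^{-2})$ as $N\to\infty$ along dyadic integers, where $\pi_N$ is the projector on the frequencies $|n|\le N$. With this meaning of the nonlinearity, $u$ solves \eqref{eq}.
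\item For all $R>0$ and $t,t'\in\R$, the measure $\rho_R$ is invariant under $\Phi(t)$, and $\Phi(t+t')=\Phi(t)\circ\Phi(t')$ almost surely.
\end{enumerate}
\end{thm}

By the Poincar\'e recurrence theorem, $\mu$-almost every solution is then recurrent in $H^s$ for $s<(\alpha-1)/2$.

The study of such measures goes back to \cite{LRS}. The case $\alpha=2$ is due to Bourgain \cite{B}. For $\alpha=1$ the measure was constructed by Tzvetkov \cite{Tz} and its invariance was proved by Deng \cite{Deng}. The measures attached to the higher conservation laws were treated in \cite{TV1,TV2,TV3,DTV}.

Later work on low regularity has relied on the special structure of the Benjamin-Ono equation. This includes the Birkhoff coordinates and sharp well-posedness \cite{GK,GKT,KLV}, the measures of \cite{Tz2}, and the perturbations of order zero considered in \cite{GL}. See also \cite{CLO} for the intermediate long wave equation. None of this applies to \eqref{eq} with $\alpha\ne1,2$.

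On the torus, the best deterministic results that we know for \eqref{eq} require $s>3/2-\alpha$. They are due to Schippa \cite{Sch} for $1<\alpha<2$ (see also \cite{MV}) and to J\"ockel \cite{J} for $\alpha<1$. This reaches the support of $\mu$ only for $\alpha>4/3$. For $\alpha<1$ the data are not in $L^2$, and they lie more than half a derivative below the deterministic threshold. Compactness arguments, as in \cite{BTT}, give solutions in law, but they neither show that the approximations converge nor produce a flow. To our knowledge Theorem~\ref{main} is new for every $\alpha\in(\alpha_0,4/3]$ other than $1$. For $\alpha=1$ it gives a different and much shorter proof of the invariance established in \cite{Deng}.

Two obstacles have to be overcome.

The first is that \eqref{eq} is quasilinear. Low frequencies transport the frequencies of size $M$ at a rate $M$, and for $\alpha\neq1$ we have no exact gauge transform to remove this effect.

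The second appears at $\alpha=1$. After one normal form, the linearized equation still contains terms of size $M^{2-2\alpha}$. For $\alpha<1$ they are unbounded, and some of them are exactly resonant.

Our approach uses no local Cauchy theory and no Bourgain spaces. We estimate $\partial_\la\Phi_\la(t)u_0$, which amounts to bounding the linearized flow in $H^{-1/2}$. In this space the transport is skew-adjoint and need not be removed. The other interactions are eliminated one dyadic scale at a time, starting from the highest. All the errors are polynomials in $u(t)$ at a single time, so the invariance of $\rho_{\la,R}$ reduces their control to gaussian computations. The resonant terms cannot be eliminated, but they form a shear: they contribute to the energy only through the variations of the quantities $\sum\phi(n)|u_n|^2$. We show that these variations are almost conserved.

Several ingredients come from earlier work. The transfer of gaussian bounds to all times is Bourgain's idea \cite{B}. Smooth truncations, and gaussian estimates at a fixed time, are used in \cite{Deng,DTV}. Normal forms go back to \cite{Sh}, and the linearized Benjamin-Ono equation on the line was studied in $H^{-1/2}$ by Ifrim and Tataru \cite{IT}. Controlling a flow by integrating derivative bounds against a reference measure is in the spirit of \cite{CDL,AF}.

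We have not optimized $\alpha_0$, and the proof gives a value close to $1$. The potential $\int u^3$ makes sense for all $\alpha>2/3$, and we leave the remaining range open. Uniqueness is proved only in the sense of part (1).

Finally we set up some notation. We fix absolute constants
\[
0<\ep\ll c_0\ll c_1\ll c_2\ll1,\qquad \kappa=c_0/4,
\]
and assume $1-\ep\le\alpha\le2$. Thus $\sigma_n^2:=|n|^{-\alpha}\le|n|^{-1+\ep}$. In exponents, $C$ is an absolute constant. We write $X\les Y$ for $X\lesssim N^{C\ep}Y$, where $N$ is the largest frequency scale involved. All bounds are uniform in $\la$.

Frequencies are nonzero integers, and $J,K,L,M,N$ are dyadic. We fix an even $\psi\in C_0^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and put $\varphi_M(n)=\psi(n/M)-\psi(2n/M)$. The space $\cH$ is the complex space $H^{-1/2}$ of functions with mean zero, with $\|w\|^2=\sum|w_n|^2/|n|$.

Let $\omega(n)=n|n|^\alpha$ and $\chi(n,p,q)=S_\la(n)S_\la(p)S_\la(q)$. The derivative along \eqref{trunc} is $\cL=\cL_0+\cL_1$, where
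\[
\cL_0=\sum_ni\omega(n)u_n\partial_n,\qquad \cL_1=-i\sum_{n=p+q}n\,\chi(n,p,q)u_pu_q\partial_n,\qquad \partial_n=\frac{\partial}{\partial u_n}.
\]
For a family of frequencies with sum zero, $\Omega$ denotes $\sum\omega(n_j)$.

\section{On the approximation of the measure $\rho_R$}\label{s:meas}
\begin{prop}\label{p:meas}
Let $R>0$. The densities $\mathbf 1_{\Sigma_R}e^{P_\la}$ converge in $L^r(d\mu)$ for every $r<\infty$, and the limit does not depend on the admissible family. The measure $\rho_{\la,R}$ is invariant under $\Phi_\la(t)$. Moreover, for $G\ge0$ and all $\la,t$,
\begin{equation}\label{transfer}
\int_{\Sigma_R}G(\Phi_\la(t)u)\,d\mu\le C_R\|G\|_{L^4(d\mu)} .
\end{equation}
\end{prop}

\begin{proof}
By orthogonality, $\|P_\la-P_N\|_{L^2}\lesssim N^{-1/2+C\ep}$ for $\la\ge N$, even if the two terms are defined by different admissible families.

Let $x$ be large, and choose $N\sim x^{9/5}$. If $u\in\Sigma_R$ and $|\cM-\cM_N|\le1$, then $\|\pi_Nu\|^2_{L^2}\lesssim_RN^{2\ep}$. Hence $|P_{\la}|\lesssim_R N^{1/2+3\ep}\le x/2$ for $\la\le N$. The Bernstein inequality for sums of independent exponential variables gives
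\[
\mu(|\cM-\cM_N|>1)\le2\exp(-cN^{1-2\ep}).
\]
For $\la\geq N$, hypercontractivity gives
\[
\mu(|P_\la-P_N|>x/2)\le C\exp\big(-c(xN^{1/2-C\ep})^{2/3}\big).
\]
Therefore $\mu(\Sigma_R\cap\{|P_\la|>x\})\le C_Re^{-cx^{6/5}}$. So $\mathbf 1_{\Sigma_R}e^{|P_\la|}$ is bounded in every $L^r$, and the convergence follows.

On the frequencies $|n|\le\la$, equation \eqref{trunc} is a finite dimensional Hamiltonian system which conserves the $L^2$ norm. The other Fourier coefficients are rotated. The invariance thus follows from the Liouville theorem. Finally, by the Cauchy-Schwarz inequality and the invariance, the square of the left side of \eqref{transfer} is at most $\int G^2d\rho_{\la,R}\cdot\int_{\Sigma_R}e^{-P_\la}d\mu$.
\end{proof}

\section{Orthogonality and counting relations}
By a polynomial we mean a finite sum of monomials $u_{p_1}\cdots u_{p_d}$ of bounded degree, with coefficients in a normed space. Its norm in $L^2(d\mu)$ is denoted by $\|F\|_2$. We recall that $\|F\|_{L^r(d\mu)}\le C_r\|F\|_2$ for $r<\infty$ (see \cite[Section 3.2]{LT}).

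A monomial is \emph{paired} if it contains two opposite frequencies. If the coefficients lie in a Hilbert space and no monomial is paired, then
\begin{equation}\label{orth}
\Big\|\sum f(p_1,\dots,p_d)u_{p_1}\cdots u_{p_d}\Big\|_2^2\lesssim\sum\|f(p_1,\dots,p_d)\|^2\sigma_{p_1}^2\cdots\sigma_{p_d}^2 .
\end{equation}

The first lemma says that differentiating along the nonlinear part of the flow costs one derivative.

\begin{lem}\label{l:cost}
Let $F$ be a Hilbert space valued polynomial of degree at most $3$ in the frequencies $\lesssim N$. Assume that none of its monomials contains three frequencies with sum zero. Let $\vartheta$ be a bounded symmetric function of three frequencies, and let
\[
\cL^\vartheta=-i\sum_{n=p+q}n\,\vartheta(-n,p,q)u_pu_q\partial_n .
\]
If the largest frequency is $\lesssim N$ on the support of $\vartheta$, then $\|\cL^\vartheta F\|_2\les N\|F\|_2$. If it is $\sim N'\gg N$, then $\|\cL^\vartheta F\|_2\les N(N/N')^{1/2}\|F\|_2$.
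\end{lem}

\begin{proof}
The Hermite expansion gives
\[
\sum_n\sigma_n^2\|\partial_nF\|_2^2+\sum_{a,b}\sigma_a^2\sigma_b^2\|\partial_a\partial_bF\|_2^2\lesssim\|F\|_2^2 .
\]
In the second case, the coefficients of the $\partial_n$ in $\cL^\vartheta$ are orthogonal to each other and independent of $F$. Their variances are $\lesssim n^2N'^{1-2\alpha}\les N^2(N/N')\sigma_n^2$, which gives the claim.

In the first case, let $\diamond$ be the Wick product. Since $p+q\ne0$,
\[
u_pu_qG=u_p\diamond u_q\diamond G+\sigma_q^2\,u_p\diamond\partial_{-q}G+\sigma_p^2\,u_q\diamond\partial_{-p}G+\sigma_p^2\sigma_q^2\,\partial_{-p}\partial_{-q}G .
\]
We apply this to $G=\partial_nF$. The last term vanishes by assumption. The first term contributes to $\|\cL^\vartheta F\|_2^2$ at most a constant times
\[
\sum_{n=p+q}n^2\sigma_p^2\sigma_q^2\|\partial_nF\|_2^2\les N^2\sum_n\sigma_n^2\|\partial_nF\|_2^2 .
\]
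After symmetrization in $a=n$ and $b=-q$, the two middle terms contribute $\sum_pu_p\diamond G_p$, where
\[
G_p=-i\sum_{a+b=p}\vartheta(-a,p,-b)\big(\omega(a)+\omega(b)\big)\sigma_a^2\sigma_b^2\,\partial_a\partial_bF .
\]
We have $|\omega(a)+\omega(b)|\lesssim|p|\max(|a|,|b|)^\alpha$. The Cauchy-Schwarz inequality then gives
\[
\sigma_p^2\|G_p\|_2^2\les|p|^{2-\alpha}(N+|p|^\alpha)\sum_{a+b=p}\sigma_a^2\sigma_b^2\|\partial_a\partial_bF\|_2^2 .
\]
The first factor is $\les N^2$, and we conclude by summing in $p$.
\end{proof}

For three frequencies with sum zero we have
\begin{equation}\label{three}
|\Omega|\sim\max_j|n_j|^\alpha\,\min_j|n_j| .
\end{equation}
Consider next four frequencies with sum zero. If three of them have the same sign, then $|\Omega|\gtrsim\min|n_j|^{1+\alpha}$. Otherwise they can be written as $b$, $b+l+l'$, $-(b+l)$, $-(b+l')$, the first two being positive, and
\begin{equation}\label{four}
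\Omega=ll'\int_0^1\!\!\int_0^1\omega''(b+\tau l+\tau'l')\,d\tau\,d\tau' .
\end{equation}

\begin{lem}\label{l:count}
Let $N_1\ge N_2\ge N_3\ge N_4$. Summing over $|n_j|\sim N_j$ with $\sum n_j=0$, we have
\[
\sum\frac{(1+|\Omega|/N_1)^{-2}}{|n_1n_2n_3n_4|}\les\frac{\varrho}{N_1N_3}
\]
with $\varrho=1$. One can take $\varrho=1/N_3$ if $N_3\gg N_4$, and also if $N_1\gg N_3$ and the sum is restricted to $|n_3+n_4|\gtrsim N_3$.
\end{lem}

\begin{proof}
Since $N_1\sim N_2$, we must show that $\sum(1+|\Omega|/N_1)^{-2}\les N_1N_4\varrho$. Let $m=n_3+n_4$.

If $N_3\gg N_4$ or $N_1\gg N_3$, then $|\Omega|\sim N_1^\alpha|m|$. In the first case this follows from \eqref{three}, applied to $(n_1,n_2,m)$ and to $(n_3,n_4,-m)$. In the second case it follows from the mean value theorem. Each value of $m$ occurs $O(N_1N_4)$ times, and we sum in $m$.

If all the $N_j$ are comparable, the quadruples with three equal signs contribute $\les N_1$. By \eqref{four}, the others contribute $\les N_1\sum_{|l|,|l'|\lesssim N_1}(1+|ll'|/N_1)^{-2}\les N_1^2$.
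\end{proof}

\section{Gaussian bounds for the linearized flow}\label{s:lin}
The linearization of \eqref{trunc} is $\partial_tw=\cA(u)w$. We describe an operator by its matrix, $(Fw)_n=\sum_kF(n,k)w_k$, and we write $p=n-k$. Then
\[
\cA=\cA_0+\cT+\sum_MV_M,\qquad \cA_0=i\omega(D),
\]
where
\begin{align*}
\cT(n,k)&=-2in\,\chi(n,k,p)\Big(1-\psi\Big(\frac{n+k}{5p}\Big)\Big)u_p,\\
V_M(n,k)&=-2in\,\chi(n,k,p)\,\psi\Big(\frac{n+k}{5p}\Big)\varphi_M(p)u_p .
\end{align*}
On the support of $\cT$, the frequencies $n$ and $k$ are comparable and have the same sign. Hence $\cA_0+\cT$ is skew-adjoint on $\cH$. On the support of $V_M$ we have $|n|,|k|\lesssim M$. We set $\cA_{\le M}=\cA_0+\cT+\sum_{M'\le M}V_{M'}$ and $\cA_{<M}=\cA_{\le M/2}$.

For a polynomial $F$ we write $F=\cO_M(b)$ if $F=\sum_{N\ge M}F_N$, where $F_N$ depends only on the frequencies $\lesssim N$ and $\|F_N\|_2\lesssim b(M/N)^\kappa$. In this notation operators are measured in the operator norm of $\cH$, and linear forms in the dual norm. This section is devoted to the following statement.

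\begin{prop}\label{p:nf}
For every large $M$ there are operator valued polynomials $Z_M=B_M+Z'_M$, $\cR_M$ and $\cE_M$ such that
\begin{equation}\label{homol}
V_M-\cL Z_M+\cA_{<M}Z_M-Z_M\cA_{\le M}=\cR_M+\cE_M ,
\end{equation}
\[
B_M=\cO_M(M^{-1/2+C\ep}),\quad Z'_M=\cO_M(M^{-1+Cc_1}),\quad \cE_M=\cO_M(M^{-\kappa}),\quad\cR_M=\cO_M(M^{Cc_1}).
\]
The matrix of $Z_M$ is supported in $|n|,|k|\lesssim M$. The matrix of $\cR_M$ is supported in $M^{1-c_0}\lesssim|n|,|k|\lesssim M$ and has the form
\begin{equation}\label{res}
\cR_M(n,k)=in\,d_M(n,u)\delta_{nk}+in\,r_M(n,k)u_nu_{-k} .
\end{equation}
Here $d_M$ and $r_M$ are real, $r_M$ does not depend on $u$, and $|\partial^\beta r_M|\lesssim M^{-1-|\beta|+Cc_1}$ for $|\beta|\le2$.
\end{prop}

\subsection{Symbols}
We deal with operators and with linear forms $Fw=\sum F(k)w_k$, respectively of the type
\[
F(n,k)=n\sum f(-n,k,p_1,\dots,p_d)u_{p_1}\cdots u_{p_d},\qquad F(k)=\sum f(k,p_1,\dots,p_d)u_{p_1}\cdots u_{p_d}.
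\]
The arguments of the symbol $f$ always have sum zero. We call $-n$ and $k$ the \emph{$w$-frequencies} and the $p_j$ the \emph{$u$-frequencies}.

Unless otherwise stated, $\|F\|_2$ is computed with the Hilbert-Schmidt norm for operators. If no monomial is paired, \eqref{orth} gives, in the two cases,
\begin{equation}\label{hs}
\|F\|_2^2\les\sum\frac{|f|^2|nk|}{|p_1\cdots p_d|},\qquad \|F\|_2^2\les\sum\frac{|f|^2|k|}{|p_1\cdots p_d|} .
\end{equation}

Fix $M$, and let $M_*\sim M^{1+c_2}$ be dyadic. We set
\[
\cD F=\cL F-\cA_{<M}F+F\cA_{\le M}\ \text{ for operators},\qquad \cD F=\cL F+F\cA_{\le M_*}\ \text{ for forms}.
\]
We write $\cD=\cD_0+\cD_1$, where $\cD_0$ collects the terms with $\cL_0$ and $\cA_0$. Then $\cD_0$ multiplies the symbol by $i\Omega$. It generates a unitary group for $\|\cdot\|_2$, so terms with different values of $\Omega$ are orthogonal.

The operation $\cD_1$ \emph{splits} one argument $n_r$ of $f$ into two frequencies $n',n''$ with $n'+n''=n_r$, and multiplies the symbol by $-in_r\chi(n_r,n',n'')$. A $u$-frequency splits into two $u$-frequencies. A $w$-frequency splits into a $u$-frequency and a $w$-frequency. In the latter case there is an additional factor $2$, and a smooth real cut-off which equals $1$ if the new $u$-frequency is $\ll|n_r|$.

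We need three tools. The first is a cancellation. Suppose that the first two arguments of $f$ are split, and that the new $u$-frequency $j$ is much smaller than both of them. Whatever their types, their total contribution to the term with frequencies $(\mathbf n,j)$ is
\[
-2i\sum_{r=1,2}(n_r+j)\,\chi(n_r+j,n_r,j)\,f(\mathbf n+je_r).
\]
The function $\xi S_\la(\xi)^2$ is odd and uniformly Lipschitz. Hence this expression is bounded by a constant times
\begin{equation}\label{cancel}
(|n_1+n_2|+|j|)\sup|f|+|n_1||j|\sup|(\partial_1-\partial_2)f| ,
\end{equation}
where the suprema are taken on the segment from $\mathbf n+je_1$ to $\mathbf n+je_2$.

The second tool is the bound, in operator norm and for any $M'$,
\begin{equation}\label{op}
\big\|\pi_{J_1}(\cA_{\le M'}-\cA_0)\pi_{J_2}\big\|_2\les(J_1J_2)^{1/2}.
\end{equation}
Indeed, each dyadic block has a smooth symbol. Up to the factor $n$, it is therefore an absolutely convergent superposition of translations composed with multiplication by translates of $\varphi_L(D)u$. Moreover $\|\varphi_L(D)u\|_{L^2(d\mu;L^\infty)}\les1$. The same proof applies if $u$ is replaced by any of its Fourier projections.

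The third tool removes the terms which oscillate fast enough.

\begin{lem}\label{l:remove}
Let $F=\sum_{N\ge M}F_N$, where $F_N$ has degree at most $3$ and all its frequencies are $\lesssim N$. Assume that no monomial has three $u$-frequencies with sum zero. Assume also that the $w$-frequencies are $\lesssim M$ for operators and $\lesssim M_*$ for forms, and that
\[
\big\|(1+|\Omega|/N)^{-1}F_N\big\|_2\lesssim b\,(M/N)^{2\kappa}.
\]
Then there is $Z=\cO_M(b/M)$, with the same $w$-frequencies as $F$, such that $F-\cD Z$ is $\cO_M(M^{C\ep}b)$ for operators and $\cO_M(M^{2c_2}b)$ for forms.
\end{lem}

\begin{proof}
Let $Z_N=(i\Omega)^{-1}\mathbf 1_{|\Omega|>N}F_N$ and $Z=\sum Z_N$. By orthogonality,
\[
\|F_N-\cD_0Z_N\|_2+N\|Z_N\|_2\lesssim b(M/N)^{2\kappa}.
\]
It remains to estimate $\cD_1Z_N$. We decompose $\cL_1$ according to its largest frequency and apply Lemma~\ref{l:cost}. The other terms are products of $Z_N$ with operators which, by \eqref{op}, have norm $\les M$, respectively $\les M_*$. We bound them by the H\"older inequality and the equivalence of moments.
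\end{proof}

\subsection{The first normal form}
Let $B_M=\cD_0^{-1}V_M$. Its symbol $g$ is real. On its support, the $u$-frequency and one of the $w$-frequencies have size $M$. We call these two \emph{high} and label them $1,2$. The remaining one is called \emph{low}, and it has size $K\lesssim M$. By \eqref{three},
\begin{equation}\label{g}
|g|+M|(\partial_1-\partial_2)g|\lesssim K^{-1}M^{-\alpha}.
\end{equation}
Hence \eqref{hs} gives $\|B_M\|_2\les M^{-1/2}$. We have $V_M-\cD B_M=-\cD_1B_M$. The symbol of this operator is $iq(-n,k,p_1,p_2)$ with $q$ real, and its $w$-frequencies are $\lesssim M$.

\begin{lem}\label{l:q}
Let $N_1\ge\dots\ge N_4$ be the sizes of $n,k,p_1,p_2$. After symmetrization in $(p_1,p_2)$, we have $|q|\,|nk|\les N_3$.
\end{lem}

\begin{proof}
If the low frequency is split, the contribution to $q$ is $\les1/M$. Two frequencies of size $M$ remain, one of them a $w$-frequency. The new $w$-frequency is $\lesssim N_3$, so the bound holds.

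If a high frequency is split, the contribution is $\les1/K$, and the low $w$-frequency remains. There are three cases.

(a) The other $w$-frequency has size $M$, and the $u$-frequencies have sizes $M$ and $L\lesssim M$. Then $N_3\sim\max(K,L)$ and $|nk|\sim KM$. If $N_3\sim M$ there is nothing to prove. Otherwise both high frequencies contribute, and \eqref{cancel} and \eqref{g} give the bound $\les(K+L)/(KM)$.

(b) The other $w$-frequency has size $J\ll M$. Then both $u$-frequencies have size $M$, and $|nk|/K\sim J\lesssim N_3$.

(c) Both $u$-frequencies are $\gg M$. Then $|nk|/K\sim M\sim N_3$.
\end{proof}

Let $C_0$ be a large constant and let
\[
\Theta=\prod_{m\in\{n,k,p_1,p_2\}}\big(1-\psi(m/M^{1-c_0})\big)\,\psi(m/C_0M).
\]
We call the support of $\Theta$ the \emph{critical region}. In the next two lemmas we say that an operator $F$ is \emph{removable} if $F-\cD Z=\cO_M(M^{-\kappa})$ for some $Z=\cO_M(M^{-1+Cc_1})$ whose $w$-frequencies are $\lesssim M$.

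\begin{lem}\label{l:noncrit}
The operator with symbol $iq(1-\Theta)$ is removable.
\end{lem}

\begin{proof}
Let $F$ be the part of the unpaired monomials which lies in a given dyadic box. By \eqref{hs} and Lemmas~\ref{l:count} and \ref{l:q},
\[
\big\|(1+|\Omega|/N_1)^{-1}F\big\|_2^2\les N_3^2\sum\frac{(1+|\Omega|/N_1)^{-2}}{|nkp_1p_2|}\les\frac{N_3\varrho}{N_1}.
\]
If $N_1\gg M$, we are in case (c) above. There $|n-k|\sim M\sim N_3$, so $\varrho=1/N_3$ and the bound is $1/N_1$. Otherwise $N_4\lesssim M^{1-c_0}$, and the bound is $\lesssim N_4/N_1\lesssim M^{-c_0}$. Thus Lemma~\ref{l:remove} applies with $b=M^{-c_0/3}$.

The paired monomials have $p_1=-p_2$ and $n=k$. They do not arise from splitting the $u$-frequency of $B_M$. Hence $|p_1|\sim M$ and $|k|=K\lesssim M^{1-c_0}$. Each term of $q$ is then of the form
\[
\text{const}\cdot\frac{(k+p)\,\beta(k,p)}{\omega(k+p)-\omega(k)-\omega(p)},\qquad p=\pm p_1,
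\]
where $\beta$ is a product of cut-offs with $\beta(k,p)-\beta(k,-p)=O(K/M)$. The denominator equals $k\omega'(p)-\omega(k)+O(K^2M^{\alpha-1})$, and $\omega'$ is even. So the terms with $p$ and $-p$ add up to $O(M^{-\alpha})$. This part is therefore a diagonal operator of norm $\lesssim M^{1-c_0-\alpha}\sum_{|p|\sim M}|u_p|^2$, which is $\cO_M(M^{-\kappa})$.
\end{proof}

\subsection{The critical region}
Here all the frequencies lie between $M^{1-c_0}$ and $2C_0M$. The symbol $q$ is a sum of three types of terms, according to which frequency was split. That frequency is, up to sign, the sum $m$ of two of the four arguments, and the term is absent if $m=0$.

By \eqref{three}, each term is $O(M^{-1+Cc_0})$. Each derivative gains a factor $M^{-1+Cc_0}$ in the directions which leave $m$ fixed, and a factor $M^{Cc_0}/|m|$ in any direction.

We shall use the following consequence of the Schur test. Consider a family of monomials of degree two whose frequencies are those of the critical region, with coefficients bounded by $b$. If each value of $n$, and each value of $k$, occurs in at most $Q$ monomials, then the resulting operator is
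\begin{equation}\label{schur}
\cO_M\big(M^{Cc_0}\,b\,Q\big).
\end{equation}

If two frequencies are positive and two are negative, let $l,l'$ be as in \eqref{four}. Then
\[
M^{\alpha-1-Cc_0}|ll'|\lesssim|\Omega|\lesssim M^{\alpha-1+Cc_0}|ll'| .
\]
Once $l$, $l'$ and one of the frequencies are given, there are $O(1)$ possible monomials.

\begin{lem}\label{l:band}
The operator with symbol $iq\Theta\big(\psi(ll'/M^{1+c_1})-\psi(ll'/M^{1-c_1})\big)$ is removable.
\end{lem}

\begin{proof}
Let $Z$ be the image of this operator under $\cD_0^{-1}$, and let $z$ be its symbol. We have $|z|\lesssim M^{-2+Cc_1}$. Each value of $n$ or $k$ occurs in $O(M^{1+Cc_1})$ monomials. Since $ll'\ne0$, no monomial is paired and $Z$ has no diagonal entries. Therefore $\|Z\|_2\lesssim M^{-1+Cc_1}$.

It suffices to show that $\cD_1Z$ is removable. We distinguish three parts, according to the two frequencies created by the splitting.

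\emph{A new $w$-frequency is less than $M^{c_2}$.} By \eqref{op}, this part is $\cO_M(M^{-1/2+Cc_2})$.

\emph{A new $u$-frequency $j$ is less than $M^{c_2}$.} Fix $j$, and consider a term $(\mathbf n,j)$ such that one of the points $\mathbf n+je_r$ lies in the support of $z$. At that point we may assume $|l|\le|l'|$. Then $|l|\lesssim M^{1/2+c_1}$ and $|l'|\gtrsim M^{1/2-c_1}$. We label the frequencies so that the pairs $\{1,2\}$ and $\{3,4\}$ have sums $\pm l$.

On the segment from $\mathbf n+je_1$ to $\mathbf n+je_2$, the sum of the first two arguments is a fixed integer. If it is zero, $z$ vanishes on the segment. The two other sums of pairs remain $\gtrsim M^{1/2-c_1}$. By \eqref{four} and the smoothness of $q$ described above,
\[
|(\partial_1-\partial_2)z|\lesssim M^{-5/2+Cc_1}
\]
on this segment. By \eqref{cancel}, the first two frequencies contribute $O(M^{-3/2+Cc_2})$ to the symbol, and so do the last two. We apply \eqref{schur} to the coefficient of $u_j$, and we sum in $j$. This part is thus $\cO_M(M^{-1/2+Cc_2})$.

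\emph{Both new frequencies are at least $M^{c_2}$.} Let $F=\sum F_N$ be this part, where $N$ is the scale of the largest frequency. By Lemma~\ref{l:cost} and \eqref{op},
\[
\|F_N\|_2\les M^{Cc_1}(M/N)^{1/2}.
\]
On the support of $z$ we have $|\Omega|\lesssim M^{\alpha+Cc_1}$. By \eqref{three}, the splitting changes $\Omega$ by at least $N^\alpha M^{c_2-Cc_0}$. Hence $|\Omega|\gtrsim N^\alpha M^{c_2-Cc_0}$ on the support of $F_N$.

The off-diagonal entries of $F$ have no monomial whose three $u$-frequencies have sum zero. So Lemma~\ref{l:remove} applies to them, with $b=M^{-c_2/2}$.

The diagonal entries arise only from splitting a $w$-frequency, and the new $u$-frequency is then $j=-p_1-p_2$. Each monomial of $Z$ thus produces at most two of them. They are unpaired, with coefficients $O(M|z|)$, and $|j|\ge M^{c_2}$. By \eqref{hs}, the square of their norm is $\lesssim M^{Cc_1-c_2}$. Hence they are $\cO_M(M^{-\kappa})$.
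\end{proof}

\noindent{\em Proof of Proposition~\ref{p:nf}.}
The left side of \eqref{homol} is $V_M-\cD Z_M$. In view of Lemmas~\ref{l:noncrit} and \ref{l:band}, it remains to treat the following parts of $iq\Theta$.

First, take the monomials with three frequencies of the same sign, or with $|ll'|\ge M^{1+c_1}$. They are unpaired. By \eqref{hs}, the square of the norm which appears in Lemma~\ref{l:remove} is at most
\[
M^{-1+Cc_0}\Big(1+\sum_{|ll'|\ge M^{1+c_1}}\frac{M^2}{(ll')^2}\Big)\lesssim M^{-c_1+Cc_0}.
\]
So this part is removable.

Second, take the monomials with $0<|ll'|\le2M^{1-c_1}$. By \eqref{schur} they give $\cO_M(M^{-c_1+Cc_0})$.

Finally, take the monomials with $ll'=0$. Those with $n=k$ have $p_1=-p_2$, and they form the first term of \eqref{res}. The others have $\{p_1,p_2\}=\{n,-k\}$. We multiply them by $1-\psi((|n|-|k|)/M^{1-c_1})$, which by \eqref{schur} creates an error $\cO_M(M^{-c_1+Cc_0})$. What is left is the second term of \eqref{res}. In this term the frequency which was split is $\pm n\pm k$, so it is at least $M^{1-c_1}$ in size. This gives the bounds on $r_M$. The bound on $\cR_M$ follows from \eqref{schur}.
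\hfill$\Box$

\section{Gaussian bounds for cubic functionals}
In this section we consider
\[
\cC(u)=\sum_{n_1+n_2+n_3=0}m(n_1,n_2,n_3)u_{n_1}u_{n_2}u_{n_3}.
\]
We assume that $m$ is supported in $|n_1|\sim|n_2|\sim M$, $|n_3|\sim K\lesssim M$, and that
\[
|m|+M|(\partial_1-\partial_2)m|\le\Lambda .
\]
We also assume that $m$ is either real and even, in which case we set $\iota=1$, or purely imaginary and odd, in which case we set $\iota=0$. The differential $d\cC$ is a linear form in the sense of Section~\ref{s:lin}.

\begin{prop}\label{p:row}
For $M$ large, there is a linear form $Y=\cO_M(\Lambda K^{-1/2}M^{-1/3})$, supported in $|k|\lesssim M_*$, such that
\begin{equation}\label{row1}
d\cC-\cL Y-Y\cA_{\le M_*}=\cO_M\big(\Lambda(K^{-1/2}+\iota)M^{-1/3}\big).
\end{equation}
Moreover, for $M'>M_*$,
\begin{equation}\label{row2}
d\cC\,Z_{M'}=\cO_{M'}\big(\Lambda M'^{-1/2+Cc_1}\big).
\end{equation}
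\end{prop}

\begin{proof}
We may assume $\Lambda=1$. Let $G=\cL_0^{-1}\cC$. Its symbol satisfies \eqref{g}. By \eqref{hs},
\[
\|d\cC\|_2\les M^{1/2},\qquad \|dG\|_2\les K^{-1}M^{-1/2}.
\]
Let $Q=\cL_1G$. The chain rule gives $\cL(dG)+dG\,\cA=d(\cL G)$, and so
\[
\cD(dG)=d\cC+F,\qquad F=dQ-dG\sum_{M'>M_*}V_{M'} .
\]
Thus $F$ is obtained from $dQ$ by inserting a bounded cut-off which restricts the $w$-frequency to $|k|\lesssim M_*$. This cut-off equals $1$ when $|k|\lesssim M$.

The symbol of $Q$ is a sum of two parts, which we bound as in Lemma~\ref{l:q}.
\begin{itemize}
\item If $n_3$ is split, the symbol is $\les1/M$, and $N_3\gtrsim K$.
\item If $n_1$ or $n_2$ is split, the symbol is $\les N_3/(KM)$, by \eqref{cancel} and \eqref{g}. In this case $N_4\lesssim K$, so $N_3\varrho\lesssim K$.
\end{itemize}
Let $F'$ be the part of the unpaired monomials of $F$ which lies in a given dyadic box. By \eqref{hs} and Lemma~\ref{l:count}, in both cases
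\[
\big\|(1+|\Omega|/N_1)^{-1}F'\big\|_2^2\les\frac{M_*^2}{M^2KN_1}.
\]
The three $u$-frequencies have sum $-k\ne0$. So Lemma~\ref{l:remove} applies with $b=K^{-1/2}M^{-1/2+2c_2}$, and it gives a form $Z$. We take $Y=dG-Z$.

The paired monomials of $F$ come from the terms $|u_a|^2|u_b|^2$ of $Q$, and in these terms $|a|,|b|\lesssim M$. If $\iota=0$, the symbol of $G$ is even and that of $Q$ is odd, so these terms cancel. If $\iota=1$, their coefficients are $\les1/M$, because $N_3\sim K$ in the second case above. Their differential then has norm at most
\[
M^{-1+C\ep}\sum_{|a|\lesssim M}|u_a|^2\Big(\sum_{|b|\lesssim M}|b||u_b|^2\Big)^{1/2},
\]
which is $\cO_M(M^{-1/2+C\ep})$. This proves \eqref{row1}.

For the part $Z'_{M'}$, the bound \eqref{row2} follows from $\|d\cC\|_2\les M^{1/2}$. In the product $d\cC\,B_{M'}$, only the entries $B_{M'}(n,k)$ with $|n|\lesssim M\ll M'$ occur. For these, $|n\,g|\lesssim M'^{-\alpha}$ and $|k|\sim M'$. No monomial is paired, so \eqref{hs} gives $\|d\cC\,B_{M'}\|_2\les M'^{-1/2}$.
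\end{proof}

We shall apply Proposition~\ref{p:row} to the dyadic pieces of two families of functionals. The pieces are obtained by inserting $\varphi_{N_1}(n_1)\varphi_{N_2}(n_2)\varphi_{N_3}(n_3)$ and relabelling.

The first family consists of $\la\partial_\la P_\la$. Its pieces have $M\sim\la$, $\Lambda\lesssim1$ and $\iota=1$.

The second family is attached to $\cR_M$. Let $\phi_{M,n}(k)$ be the even part, with respect to $k$, of $\sgn(n)r_M(n,k)-\sgn(k)r_M(k,n)$. Set
\[
I_{M,n}(u)=\sum_k\phi_{M,n}(k)|u_k|^2 .
\]
Then $\cL I_{M,n}$ is cubic, with symbol $\frac{2i}3\chi\sum_jn_j\phi_{M,n}(n_j)$. Its piece at the scales $(M',K)$ vanishes unless $M'\gtrsim M^{1-c_0}$ and $K\lesssim M$. The function $k\phi_{M,n}(k)$ is odd, so the bounds on $r_M$ show that this piece has
\begin{equation}\label{Lambda}
\Lambda\lesssim KM^{-1+Cc_1},\qquad\iota=0 .
\end{equation}

\section{Deterministic theory}
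Fix $T>0$ and $0<\eta<\ep$. We list in a sequence $(F_\nu)$ the following polynomials:
\begin{itemize}
\item the terms $F_N$ of all the decompositions $\cO(\cdot)$ in Proposition~\ref{p:nf}, and in Proposition~\ref{p:row} applied to the two families above;
\item the functions $S_{2\la}(n)u_n$, whose norms are $\lesssim|n|^{-\alpha/2}$;
\item for $n\ne0$, the sums of $S_\la(p)S_\la(q)u_pu_q$ over $p+q=n$ with $N/2<\max(|p|,|q|)\le N$, whose norms are $\lesssim N^{-1/2+C\ep}$.
\end{itemize}
Each $F_\nu$ comes with a scale $N_\nu$ and a number $b_\nu\ge N_\nu^{-C}$. It depends only on the frequencies $\lesssim N_\nu$, and $\|F_\nu\|_2\lesssim b_\nu$. At most $O(N^C)$ of these polynomials have scale $N$, and only finitely many are nonzero when $\la$ stays bounded.

The coefficients of $F_\nu$ depend on $\la$ only through the multipliers. They are $O(N_\nu^C)$, as are their images under $\la\partial_\la$, and they do not depend on $\la$ once $\la\gg N_\nu$.

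Given $u_0$, we write $u^\la(t)=\Phi_\la(t)u_0$ and
\[
y_\nu(\la)=\sup_{|t|\le T}\frac{\|F_\nu(u^\la(t))\|}{b_\nu N_\nu^\eta}.
\]
If $\sup_\nu y_\nu(\la)\le A$, then every polynomial which was shown to be $\cO_M(b)$ is bounded along $u^\la$ by $CAM^\eta b$.

\begin{prop}\label{p:det}
For every $A\geq1$ there are $C_A$ and $\la_A$ such that, if $\la\ge\la_A$ and $\sup_\nu y_\nu(\la)\le A$, then
\[
\sup_{|t|\le T}|\partial_\la u^\la_n(t)|\le C_A|n|^{1/2}\la^{-1-\kappa}\qquad\text{for all }n .
\]
\end{prop}

\begin{proof}
We may assume $|n|\le\la$, since the other coefficients do not depend on $\la$. We write $u=u^\la$, and we let $C_A$ change from line to line.

Fix $|t_0|\le T$. Let $w$ solve $\partial_tw=\cA(u(t))w$, with $w(t_0)$ real, of norm one, and supported on the frequencies $\pm n$. Let $h(t)$ be the supremum of $\|w\|$ between the times $t_0$ and $t$. We first prove that $h\le C_A$ on $[-T,T]$.

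\emph{Step 1: the change of variables.} Choose $M_0=M_0(A)$ large, so that in particular $\sum_{M>M_0}\|Z_M(u(t))\|\le1/4$. Set $x_M=w$ for $M\gg\la$, and define downwards
\[
x_{M/2}=(1-Z_M)x_M,\qquad M>M_0 .
\]
Then $\|x_M\|\sim\|w\|$ and $w-x_M=\sum_{M'>M}Z_{M'}x_{M'}$. By \eqref{homol} and induction,
\[
\partial_tx_M=\cA_{\le M}x_M+e_M,\qquad e_M=\sum_{M'>M}(1-Z_{2M})\cdots(1-Z_{M'/2})(\cR_{M'}+\cE_{M'})x_{M'} .
\]
The supports of the matrices show that $Z_{M''}\cR_{M'}$, $\cR_{M'}Z_{M''}$ and $Z_{M''}^*\cR_{M'}$ vanish unless $M''\gtrsim M'^{1-c_0}$. When they do not vanish, their norms are at most $C_AM''^{-1/3}$. Consequently
\begin{equation}\label{err}
\Big\|e_M-\sum_{M'>M}\cR_{M'}w\Big\|\le C_A\|w\|,\qquad \sum_{M>M_0}|\langle\cR_Mw,w-x_{M_0}\rangle|\le C_A\|w\|^2 .
\end{equation}

\emph{Step 2: cubic functionals.} Let $\cC$ be a piece of one of our two families, at scales $(M,K)$ with $M_*\ge M_0$. Let $Y$ be given by Proposition~\ref{p:row}, and let $\cE$ be the left side of \eqref{row1}. With $x=x_{M_*}$ we have
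\[
d\cC\,w=\frac d{dt}(Yx)+\cE x-Ye_{M_*}+\sum_{M'>M_*}d\cC\,Z_{M'}x_{M'} .
\]
The form $Y$ sees only frequencies $\lesssim M_*$. By \eqref{err}, the projection of $e_{M_*}$ on these frequencies has norm at most $C_AM^{Cc_1}\|w\|$. By \eqref{row2}, and since $c_1\ll c_2$, the last sum is at most $C_A\Lambda M^{-1/2-c_2/4}\|w\|$. As $K\lesssim M$, we obtain
\begin{equation}\label{cubic}
\Big|\int_{t_0}^td\cC\,w\,dt'\Big|\le C_A\Lambda\big(K^{-1/2}M^{-c_2/4}+\iota M^{-1/4}\big)h(t).
\end{equation}

\emph{Step 3: the resonant terms.} Let $M>M_0$ and $Y_k=\overline{u_k}w_k$. The first term of \eqref{res} is skew-adjoint. Since $r_M$ is real and $\re Y_k$ is even in $k$,
\begin{align*}
\re\langle\cR_Mw,w\rangle&=\sum_{a,k}\sgn(a)r_M(a,k)\big(\im Y_a\re Y_k-\re Y_a\im Y_k\big)\\
&=\frac12\sum_{|a|\lesssim M}\im Y_a\;dI_{M,a}\,w .
\end{align*}
At time $t_0$ the function $w$ has only two Fourier modes, so $|dI_{M,a}\,w|\le C_AM^{-1+Cc_1}$ at that time. Moreover
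\[
\frac d{dt}\big(dI_{M,a}\,w\big)=d(\cL I_{M,a})\,w .
\]
We apply \eqref{cubic} to the pieces of $\cL I_{M,a}$, and we sum using \eqref{Lambda}. This gives
\[
|dI_{M,a}\,w|(t)\le C_AM^{-1/2-c_2/5}h(t).
\]
On the other hand, $\sum_{|a|\lesssim M}|Y_a|\le C_AM^{1/2+C\ep}\|w\|$. Therefore
\begin{equation}\label{shear}
|\re\langle\cR_Mw,w\rangle|\le C_AM^{-c_2/6}h(t)^2 .
\end{equation}

\emph{Step 4: the energy estimate.} The operator $\cA_0+\cT$ is skew-adjoint, and the norm of $\sum_{M\le M_0}V_M$ is at most $C_A$. By \eqref{err} and \eqref{shear},
\[
\Big|\frac d{dt}\|x_{M_0}\|^2\Big|\le C_Ah(t)^2 .
\]
The Gronwall lemma gives $h\le C_A$ on $[-T,T]$.

\emph{Step 5: duality.} The function $v=\partial_\la u^\la$ solves
\[
\partial_tv=\cA v-\partial_x\nabla(\partial_\la P_\la)(u),\qquad v(0)=0 .
\]
Since $\partial_x^{-1}\cA$ is symmetric in $L^2$,
\[
\frac d{dt}\int(\partial_x^{-1}v)\,w=-d(\partial_\la P_\la)\,w .
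\]
We integrate between $0$ and $t_0$ and apply \eqref{cubic} to the pieces of $\la\partial_\la P_\la$. We get
\[
\Big|\int\partial_x^{-1}v(t_0)\,w(t_0)\Big|\le C_A\la^{-1-c_2/4}.
\]
We conclude by taking $w(t_0)$ proportional to $|n|^{1/2}\cos nx$ and to $|n|^{1/2}\sin nx$.
\end{proof}

\section{Invariance of $\rho_R$}
For a given $\la$, the hypothesis of Proposition~\ref{p:det} holds with large probability. We need it for all large $\la$ simultaneously, with the same $A$.

\begin{prop}\label{p:all}
For $\mu$-almost every $u_0$ there are $A$ and $\la_1$ such that $y_\nu(\la)\le A$ for all $\nu$ and all $\la\ge\la_1$.
\end{prop}

\begin{proof}
It suffices to work on $\Sigma_R$ with $R$ fixed. For every $r\geq2$,
\[
\sup_{|t|\le T}\|F_\nu(u^\la(t))\|^r\le\|F_\nu(u_0)\|^r+r\int_{-T}^T\big(\|F_\nu\|^{r-1}\|\cL F_\nu\|\big)(u^\la(t))\,dt .
\]
We have the crude bound $\|\cL F_\nu\|_2\lesssim N_\nu^C$. By \eqref{transfer} and the equivalence of moments,
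\[
\int_{\Sigma_R}y_\nu(\la)^r\,d\mu\le C_{r,R,T}\,N_\nu^{C-\eta r},
\]
where the exponent $C$ does not depend on $r$.

Let $C_*$ be a large absolute constant, and let $dm=\la^{-1-\kappa/2}d\la$, which is a finite measure on $[1,\infty)$. For $r$ large, the function
\[
\Xi(\la)=\sum_\nu N_\nu^{C_*}y_\nu(\la)^r
\]
has an integral over $\Sigma_R$ which is bounded uniformly in $\la$. By the Fubini theorem and the Fatou lemma, almost surely
\[
\int_1^\infty\Xi\,dm<\infty,\qquad\liminf_{\la\to\infty}\Xi(\la)<\infty .
\]
Hence there is $A\ge2$ such that $\sup_\nu y_\nu(\la_1)\le A/2$ for arbitrarily large $\la_1$. We may also assume that $|(u_0)_n|\le A|n|^{-\alpha/2+\eta}$ for all $n$. We choose such a $\la_1\ge\la_A$ with $\int_{\la_1}^\infty\Xi\,dm<1$, to be taken large in terms of $A$.

The function $\sup_\nu y_\nu$ is continuous, since locally only finitely many terms are nonzero. Suppose that it first reaches the value $A$ at some $\la_2>\la_1$, and that $y_\nu(\la_2)=A$.

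On $[\la_1,\la_2]$ we use Proposition~\ref{p:det} and the properties of the coefficients of $F_\nu$. They show that $y_\nu$ is Lipschitz, with
\[
|\partial_\la y_\nu|\le C_AN_\nu^{C_*}\la^{-1-\kappa}\le N_\nu^{C_*}\la^{-1-\kappa/2}
\]
if $\la_1$ is large enough. Since $y_\nu$ goes from at most $A/2$ to $A$, it is at least $A/2\ge1$ on an interval of $m$-measure at least $N_\nu^{-C_*}$. This contradicts $\int_{\la_1}^\infty\Xi\,dm<1$.
\end{proof}

\noindent{\em Proof of Theorem~\ref{main}.}
We take $\alpha_0=1-\ep$, and we apply Propositions~\ref{p:det} and \ref{p:all} for countably many $T\to\infty$ and $\eta\to0$.

For almost every $u_0$, each $u_n^\la(t)$ converges uniformly on $[-T,T]$, at the rate $O(|n|^{1/2}\la^{-\kappa})$. Moreover
\[
\sup_{\la\ge\la_1}\sup_{|t|\le T}|u_n^\la(t)|\lesssim A|n|^{-\alpha/2+\eta}.
\]
This gives the convergence in $C([-T,T];H^s)$ for $s<(\alpha-1)/2$.

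Given two admissible families with profiles $\zeta_1$ and $\zeta_2$, the profile
\[
\zeta_1\sin^2(\log\la)+\zeta_2\cos^2(\log\la)
\]
is admissible. It coincides with each of $\zeta_1$ and $\zeta_2$ along a sequence $\la\to\infty$. So the two limits agree almost surely, and (1) is proved.

The third group of polynomials $F_\nu$ shows that the part of the $n$-th Fourier coefficient of $(S_\la u^\la)^2$ which comes from the scale $N$ is $O(AN^{-1/3})$. This holds uniformly in $n\ne0$, $|t|\le T$ and $\la\ge\la_1$, and it passes to the limit $u$. Hence $\partial_x(\pi_Nu)^2$ and $\partial_xS_\la(S_\la u^\la)^2$ converge in $C([-T,T];H^{-2})$, and they have the same limit. Passing to the limit in \eqref{trunc} proves (2).

Let $f$ be bounded and continuous on $H^s$. By Proposition~\ref{p:meas} and part (1),
\[
\int f\circ\Phi(t)\,d\rho_R=\lim_{\la\to\infty}\int f\circ\Phi_\la(t)\,d\rho_{\la,R}=\lim_{\la\to\infty}\int f\,d\rho_{\la,R}=\int f\,d\rho_R .
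\]
So $\rho_R$ is invariant.

Finally, by \eqref{transfer} and part (1), the difference $\Phi_\la(t)\Phi_\la(t')-\Phi(t)\Phi_\la(t')$ tends to $0$ in measure on $\Sigma_R$. By the Lusin theorem, $\Phi(t)$ is continuous on compact sets of measure arbitrarily close to one. Using \eqref{transfer} and the invariance of $\rho_R$ once more, we see that $\Phi(t)\Phi_\la(t')\to\Phi(t)\Phi(t')$ in measure on $\Sigma_R$. Since $\Phi_\la(t)\Phi_\la(t')=\Phi_\la(t+t')$, this proves (3).
\hfill$\Box$

\end{document}
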